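# Tables and pegs on the sphere: Dyson's conjecture is false, and the cyclic peg theorem is true

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyson proved in 1951 that every continuous function on the unit sphere is constant on the vertices of some square inscribed in a great circle. He conjectured that the same holds for inscribed squares of every smaller size. This is the Table Problem. We disprove the conjecture for every smaller size. We also show that shape, unlike size, can always be prescribed: every $C^1$ Jordan curve on the sphere contains a similar copy of every cyclic quadrilateral. This proves and extends a conjecture of Naseri Sadr. The second proof uses a chord-midpoint construction related to the spherical midpoint method of McLachlan, Modin and Verdier.

## 1. Introduction

Let $S^2\subset\mathbb R^3$ be the unit sphere. A *table of side $s$* for $f:S^2\to\mathbb R$ is a Euclidean square of side $s$, with vertices on $S^2$, at whose four vertices $f$ takes the same value. Necessarily $0<s\le\sqrt2$.

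### 1.1 The Table Problem

**Conjecture.** *Every continuous $f:S^2\to\mathbb R$ has a table of side $s$, for every $s\in(0,\sqrt2]$.*

This Knaster-type conjecture appears in Dyson's paper [Dy] and in Matschke's survey [Ma]. It is Problem 2.14 of the K3 problem list [K3], and is stated as open in [NS3] (2026). The main previous results are the following.

- Dyson [Dy] proved the case $s=\sqrt2$; see [Va] for a recent treatment. Livesay [Li] extended this to rectangles inscribed in a great circle.
- Floyd [Fl] proved the analogue for any three points.
- Naseri Sadr [NS1] proved the conjecture, for every $s$, for even functions.
- Planar versions were proved by Fenn [Fe] and Naseri Sadr [NS3].
- Karasev [Ka] showed that the analogue for arbitrary concyclic quadruples fails. His result leaves squares open.

We settle every remaining value of $s$.

**Theorem 1.** *For every $s\in(0,\sqrt2)$ there is a real polynomial whose restriction to $S^2$ has no table of side $s$.*

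Thus Dyson's value $s=\sqrt2$ is the only one for which the conjecture holds. The proof is elementary and self-contained.

### 1.2 Spherical pegs

Greene and Lobb proved that every smooth Jordan curve in the plane inscribes every rectangle [GL1], and every cyclic quadrilateral [GL2], up to similarity.

On the sphere the best previous result is due to Naseri Sadr [NS2]: a smooth Jordan curve $\gamma\subset S^2$ with $\gamma\cap(-\gamma)=\emptyset$ inscribes rectangles of all aspect ratios. He conjectured that the hypothesis on antipodal points can be removed [NS2, Conjecture 1], and he left general cyclic quadrilaterals open. We settle both questions.

**Theorem 2.** *Let $\gamma\subset S^2$ be a $C^1$-embedded circle, and let $q_1,\dots,q_4$ be distinct points on a Euclidean circle. Then $\gamma$ contains four points which form, in $\mathbb R^3$, a similar copy of $(q_1,\dots,q_4)$.*

Taking $\gamma$ to be a round circle shows that no other quadruples have this property. The proof uses Lagrangian surgery and a theorem of Fukaya and Irie, both stated in §3.1.

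### 1.3 The method

The spherical midpoint method [MMV1] joins two points $w,W\in S^2$ by the rule
$$
W-w=h\;n\times\nabla H(n),\qquad n=\frac{w+W}{|w+W|}. \tag{1}
$$
Its key idea is to avoid geodesics. One takes a straight chord in an ambient vector space, where the midpoint relation is linear and respects quadratic invariants, and one returns to the sphere by projecting along rays. The result is symplectic. In [MMV2] the method is identified with the reduction, under the Hopf map, of the linear midpoint rule on $\mathbb C^2$.

We work with the diagonals of an inscribed quadrilateral, which are two chords with a common weighted midpoint.

For Theorem 1, coordinates like those in (1) parametrise the squares with a horizontal diagonal, and the linear midpoint identity controls perturbations of the height function. The additional ingredient is an explicit cancellation, in the spirit of the Whitney trick, of the tables around the north pole against those around the south pole.

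For Theorem 2, in the spirit of the spherical midpoint method, we impose the linear midpoint relation in $\mathbb C^2$, and the quadratic constraints then force the correct configuration on $S^2$. This removes the singularity at antipodal pairs which limits the argument of [NS2]. The subsequent scheme, surgery followed by a Maslov index obstruction, is that of Greene and Lobb [GL2]; see also [GL3] for higher dimensions.

Sections 2 and 3 are independent, and each has its own notation.

## 2. Proof of Theorem 1

Fix $s\in(0,\sqrt2)$. Put
$$
r=s/\sqrt2=\sin\rho,\qquad c=\cos\rho,\qquad 0<\rho<\pi/2 .
$$
Write $x,y,z$ for the coordinate functions, and $t_+=\max(t,0)$.

The tables of the function $z$ are the horizontal squares, which lie on the circles $z=\pm c$. We move a square from the upper circle to the lower one, keeping one diagonal horizontal. We dig a thin trench along the path of its highest vertex and raise a thin ridge along the path of its lowest vertex. Lemma 3 shows that this creates no tables far from the chosen motion. A small perturbation then destroys all tables.

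### 2.1 Midpoint coordinates

Every inscribed square of side $s$ can be labelled as
$$
p_1=cn+rd,\qquad p_2=cn-rm,\qquad p_3=cn-rd,\qquad p_4=cn+rm,
$$
with $(n,m,d)$ a positive orthonormal frame. The labelling is unique up to cyclic shifts. So labelled squares form the compact manifold $SO(3)$. The vector $n$ is the normalised midpoint of both diagonals, and
$$
z(p_1)+z(p_3)=z(p_2)+z(p_4). \tag{2}
$$

For real $\psi,\lambda$ put
$$
P(\psi,\lambda)=(\sin\psi\cos\lambda,\ \sin\psi\sin\lambda,\ \cos\psi),\qquad d(\lambda)=(-\sin\lambda,\cos\lambda,0).
$$
Zero is a regular value of the function $z(p_1)-z(p_3)=2r\,z(d)$ on $SO(3)$. Its zero set $Z$ is a torus, parametrised diffeomorphically by the squares $Q(\varphi,\lambda)$, $(\varphi,\lambda)\in(\mathbb R/2\pi\mathbb Z)^2$, with vertices
$$
\begin{aligned}
p_1(\varphi,\lambda)&=cP(\varphi,\lambda)+r\,d(\lambda), & p_2(\varphi,\lambda)&=P(\varphi-\rho,\lambda),\\
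p_3(\varphi,\lambda)&=cP(\varphi,\lambda)-r\,d(\lambda), & p_4(\varphi,\lambda)&=P(\varphi+\rho,\lambda).
\end{aligned}
$$
For $0<\varphi<\pi$, the chord from $p_3$ to $p_1$ is the step (1) with $h=2r$ and $H$ the colatitude. The heights of the vertices are
$$
z(p_1)=z(p_3)=c\cos\varphi,\quad z(p_2)=c\cos\varphi+r\sin\varphi,\quad z(p_4)=c\cos\varphi-r\sin\varphi. \tag{3}
$$

Let $X:S^2\to\mathbb R$ be the median of the three functions $-\sqrt{x^2+y^2}$, $2x$ and $\sqrt{x^2+y^2}$. It is Lipschitz, and $X(P(\psi,\lambda))=\sin\psi$ whenever $|\lambda|\le\pi/3$. Define nonnegative Lipschitz functions
$$
a=r\,(cX+rz)_+,\qquad b=r\,(cX-rz)_+ .
$$
For all $\psi$ and all $|\lambda|\le\pi/3$,
$$
a(P(\psi,\lambda))=r\,(\sin(\psi+\rho))_+,\qquad b(P(\psi,\lambda))=r\,(\sin(\psi-\rho))_+ . \tag{4}
$$

Define $\delta\in(0,\pi/2)$ by $\sin\delta=r\sin(\pi/12)$. Then $\delta<\pi/12$ and $\delta<\rho/2$. Put
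$$
M=\{y=0\}\cap S^2,\qquad N=\{|y|\le\sin\delta\}\cap S^2 .
$$

### 2.2 The trench and the ridge

Let $0<\kappa\le\frac15\sin\delta$, so that $\kappa\pi<\pi/12$. Consider the compact sets
$$
\begin{aligned}
A&=\{p_2(\varphi,\kappa\varphi):0\le\varphi\le\pi\}, &
I&=\{p_4(\varphi,\lambda):\varphi\in\{0,\pi\},\ -\pi/3\le\lambda\le\kappa\varphi\},\\
B&=\{p_4(\varphi,\kappa\varphi):0\le\varphi\le\pi\}, &
J&=\{p_2(\varphi,\lambda):\varphi\in\{0,\pi\},\ \kappa\varphi\le\lambda\le\pi/3\}.
\end{aligned}
$$
We claim that
$$
A\cap B=A\cap I=B\cap J=\emptyset .
$$
For $|\lambda|\le\pi/3$, the point $P(\psi,\lambda)$ determines $\psi$ modulo $2\pi$. It also determines $\lambda$ unless $\sin\psi=0$. On $A$ we have $\psi\in[-\rho,\pi-\rho]$ and $\lambda=\kappa(\psi+\rho)$. On $B$ we have $\psi\in[\rho,\pi+\rho]$ and $\lambda=\kappa(\psi-\rho)$. Since $\rho<\pi/2$, the three intersections can be checked as follows.

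- A point of $A\cap B$ would have $\psi\in[\rho,\pi-\rho]$ and two different values of $\lambda$.
- A point of $A\cap I$ would have $\psi=\rho$ and $\lambda=2\kappa\rho\le0$.
- A point of $B\cap J$ would have $\psi=\pi-\rho$ and $\lambda=\kappa(\pi-2\rho)\ge\kappa\pi$.

Each is impossible, which proves the claim.

We can therefore choose smooth functions $\chi_A,\chi_B:S^2\to[0,1]$ with disjoint supports, equal to $1$ near $A$ and near $B$ respectively, supported within distance $\kappa$ of those arcs, and satisfying
$$
I\cap\operatorname{supp}\chi_A=\emptyset,\qquad J\cap\operatorname{supp}\chi_B=\emptyset. \tag{5}
$$
Let $W$ be the union of the two supports. Then $W\subset\{|y|\le5\kappa\}\subset N$. Define the Lipschitz function
$$
f_0=z-\chi_A\,a+\chi_B\,b .
$$

**Lemma 3.** *If $\kappa$ is small enough, every table of $f_0$ of side $s$ is of one of the following kinds:*

1. *it is horizontal and has no vertex in $W$;*
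2. *after cyclic relabelling, it is $Q(\varphi,\lambda)$ with $0\le\varphi\le\pi$ and $|\lambda|<\delta$.*

*Proof.* Off $W$ we have $f_0=z$, so a table with no vertex in $W$ is horizontal.

Suppose that for a sequence $\kappa\to0$ there are tables which have a vertex in $W$ and are not of the second kind. Pass to a subsequence along which they converge to a square $(p_1,\dots,p_4)$ and their levels converge to a number $e$. At least one $p_j$ lies in $M$. Every $p_j\notin M$ has height $e$. Since $z-a\le f_0\le z+b$, and $a,b$ do not depend on $\kappa$, every vertex $P(\psi,0)\in M$ satisfies
$$
\cos\psi-r\,(\sin(\psi+\rho))_+\ \le\ e\ \le\ \cos\psi+r\,(\sin(\psi-\rho))_+ . \tag{6}
$$

At most two vertices lie in $M$, because the plane of the square has distance $c>0$ from the origin. If only one did, the other three would have height $e$. The square would then be horizontal and centred on the $z$-axis, so the opposite vertex would lie in $M$ too. Hence exactly two vertices lie in $M$.

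*Suppose that they are adjacent.* The opposite side is horizontal, at height $e$. So the side with endpoints in $M$ is also horizontal. Its endpoints are $P(\pm\sigma,0)$ or $P(\pi\pm\sigma,0)$, where $\sin\sigma=r/\sqrt2$ and $0<\sigma<\rho$. Put $\epsilon=1$ in the first case and $\epsilon=-1$ in the second. The midpoint of this side is $(0,0,\epsilon\cos\sigma)$. The midpoints of two opposite sides have inner product $c^2-r^2/2$, so
$$
\epsilon e\cos\sigma=c^2-r^2/2 .
$$
Use the left inequality of (6) at $\psi=-\sigma$ if $\epsilon=1$, and the right inequality at $\psi=\pi+\sigma$ if $\epsilon=-1$. In both cases
$$
\epsilon e\ \ge\ \cos\sigma-r\sin(\rho-\sigma)=c\cos(\rho-\sigma)>c^2\cos\sigma .
$$
Thus $\epsilon e\cos\sigma>c^2(1-r^2/2)>c^2-r^2/2$, a contradiction.

*So they are opposite.* Relabel so that $p_2,p_4\in M$. Then $n$ and $m$ lie in the plane $y=0$. After a further shift by two if necessary, $d=(0,1,0)$. The square is therefore $Q(\varphi,0)$ for some $\varphi$, and $e=z(p_1)=c\cos\varphi$.

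Suppose that $\sin\varphi<0$. By (3), the left inequality of (6) at $p_4$ and the right inequality at $p_2$ give
$$
-\sin\varphi\le\sin(\varphi+2\rho),\qquad -\sin\varphi\le\sin(\varphi-2\rho).
$$
Adding them gives $0\le4c^2\sin\varphi$, a contradiction. So we may take $\varphi\in[0,\pi]$.

Far enough along the sequence, the first and third vertices lie outside $W$, so they have equal heights. These tables are thus $Q(\varphi_k,\lambda_k)$, at level $c\cos\varphi_k$, with $\varphi_k\to\varphi$ and $\lambda_k\to0$.

If $\varphi_k<0$ infinitely often, then $\varphi=0$. The function $b$ vanishes near $P(-\rho,0)$. For large such $k$ the second vertex therefore satisfies $f_0\le z<c\cos\varphi_k$, which is impossible.

If $\varphi_k>\pi$ infinitely often, then $\varphi=\pi$. The function $a$ vanishes near $P(\pi+\rho,0)$. For large such $k$ the fourth vertex satisfies $f_0\ge z>c\cos\varphi_k$, which is also impossible.

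So the tables are eventually of the second kind, contrary to assumption. ∎

From now on fix such a $\kappa$, together with $\chi_A$ and $\chi_B$.

### 2.3 The perturbation

Choose $w\in(0,\pi/6)$ so small that
$$
\chi_A=1\text{ near }p_2(\varphi,\lambda)\ \text{ and }\ \chi_B=1\text{ near }p_4(\varphi,\lambda)
\quad\text{if }0\le\varphi\le\pi,\ |\lambda-\kappa\varphi|\le w. \tag{7}
$$
Choose a continuous, odd, $\pi$-periodic function $g:\mathbb R\to\mathbb R$ with
$$
g>0\text{ on }(0,\pi/3),\qquad g=2\text{ on }[w,\pi/6],\qquad g=0\text{ on }[\pi/3,2\pi/3].
$$
For $0<\mu<\pi/2$ we have $g(\mu)-g(\mu+\pi/2)=g(\mu)+g(\pi/2-\mu)>0$. The left side changes sign when $\mu$ is increased by $\pi/2$. Hence
$$
g(\mu)=g(\mu+\pi/2)\quad\Longrightarrow\quad\mu\in\tfrac\pi2\mathbb Z. \tag{8}
$$

**Lemma 4.** *There is a continuous $u:S^2\to\mathbb R$ which vanishes on $N$ and satisfies*
$$
u(p_1(\varphi,\lambda))=u(p_3(\varphi,\lambda))=g(\lambda-\kappa\varphi) \tag{9}
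$$
*for all $(\varphi,\lambda)\in\big([0,\pi]\times[-\delta,\delta]\big)\cup\big(\{0,\pi\}\times\mathbb R\big)$.*

*Proof.* We check that the prescriptions are consistent. The height $c\cos\varphi$ of a point in (9) determines $\varphi$.

Suppose $0<\varphi<\pi$ and $|\lambda|\le\delta$. Then both $y(p_1)$ and $-y(p_3)$ are at least
$$
r\cos\delta-c\sin\delta=\sin(\rho-\delta)>\sin\delta .
$$
So these points lie outside $N$, and the sign of $y$ distinguishes $p_1$ from $p_3$. Changing $\lambda$ rotates them about the $z$-axis, so each of them determines $\lambda$.

Suppose $\varphi\in\{0,\pi\}$. Then the points are $(0,0,c\cos\varphi)\pm r\,d(\lambda)$. Each determines $\lambda$ modulo $\pi$, which suffices because $g$ is $\pi$-periodic. If such a point lies in $N$, then $|\cos\lambda|\le\sin(\pi/12)$. In that case $\lambda-\kappa\varphi\in[\pi/3,2\pi/3]$ modulo $\pi$, where $g$ vanishes.

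So $u$ is well defined on a finite union of compact sets and is continuous on each. Extend it by Tietze's theorem. ∎

For $\eta>0$ define
$$
f_\eta=f_0+\eta\,(u-\chi_A+\chi_B)=z-\chi_A\,(a+\eta)+\chi_B\,(b+\eta)+\eta u .
$$

**Proposition 5.** *For all sufficiently small $\eta>0$, the function $f_\eta$ has no table of side $s$.*

*Proof.* Suppose that $f_\eta$ has a table $Q^\eta=(p_1^\eta,\dots,p_4^\eta)$ for a sequence $\eta\to0$. We may assume that $Q^\eta$ converges to a square $Q^*$, which is a table of $f_0$. All statements below concern sufficiently small $\eta$ in this sequence. We treat the two kinds in Lemma 3 in turn.

**First kind.** Here $Q^*=Q(\varphi^*,\lambda^*)$ with $\varphi^*\in\{0,\pi\}$, and no vertex lies in $W$. So $f_\eta=z+\eta u$ at the vertices of $Q^\eta$. By (2),
$$
u(p_1^\eta)+u(p_3^\eta)=u(p_2^\eta)+u(p_4^\eta).
$$
Put $\mu=\lambda^*-\kappa\varphi^*$. The second and fourth vertices of $Q^*$ are the points $p_1(\varphi^*,\lambda^*\pm\pi/2)$. Passing to the limit and using (9) gives $g(\mu)=g(\mu+\pi/2)$. By (8), $Q^*$ is a relabelling of $Q(\varphi^*,\kappa\varphi^*)$. That square has a vertex in $A\subset W$, a contradiction.

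**Second kind.** Here $Q^*=Q(\varphi^*,\lambda^*)$ with $0\le\varphi^*\le\pi$ and $|\lambda^*|<\delta$. Put $\mu=\lambda^*-\kappa\varphi^*$, so that $|\mu|\le\pi/6$.

The first and third vertices of $Q^*$ lie outside $N$, so $f_\eta=z+\eta u$ near them. By (9), $u=g(\mu)$ at both. Therefore
$$
z(p_1^\eta)-z(p_3^\eta)=\eta\,\big(u(p_3^\eta)-u(p_1^\eta)\big)=o(\eta).
$$
Since $Z$ is a regular level set, $Q^\eta$ lies within $o(\eta)$ of a square $Q(\varphi,\lambda)\in Z$. Here $(\varphi,\lambda)$ depends on $\eta$ and tends to $(\varphi^*,\lambda^*)$. Write
$$
p_j=p_j(\varphi,\lambda),\qquad F_j=f_\eta(p_j)-c\cos\varphi,\qquad t=r\sin\varphi .
$$
The function $f_0$ is Lipschitz and $u-\chi_A+\chi_B$ is uniformly continuous. So $f_\eta(p_j)=f_\eta(p_j^\eta)+o(\eta)$, and the four numbers $F_j$ agree up to $o(\eta)$. Since $F_1=\eta u(p_1)$, we obtain
$$
F_2=\eta\,g(\mu)+o(\eta),\qquad F_4=\eta\,g(\mu)+o(\eta). \tag{10}
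$$

As $|\lambda|<\delta$, the points $p_2$ and $p_4$ lie in $N$, where $u=0$. By (4), $a(p_2)=b(p_4)=t_+$. With (3) this gives
$$
\begin{aligned}
F_2&=t-\chi_A(p_2)\,(t_++\eta)+\chi_B(p_2)\,(b(p_2)+\eta),\\
F_4&=-t+\chi_B(p_4)\,(t_++\eta)-\chi_A(p_4)\,(a(p_4)+\eta).
\end{aligned} \tag{11}
$$
In particular,
$$
t\ge0\quad\Longrightarrow\quad F_2\ge-\eta\ \text{ and }\ F_4\le\eta. \tag{12}
$$
There are three cases.

*Case $|\mu|\le w$.* By (7), $\chi_A(p_2)=\chi_B(p_4)=1$, and hence $\chi_B(p_2)=\chi_A(p_4)=0$. Then (11) gives $F_2\le-\eta$ and $F_4\ge\eta$. This contradicts (10).

*Case $\mu<-w$.* Now $g(\mu)=-2$. By (10) and (12), applied to $F_2$, we have $t<0$ for all small $\eta$. Since $\varphi\to\varphi^*\in[0,\pi]$, this forces $\varphi^*\in\{0,\pi\}$. So $p_4$ tends to a point of $I$, and $\chi_A(p_4)=0$ by (5). Then (11) gives $F_4\ge-t>0$. This contradicts (10).

*Case $\mu>w$.* Now $g(\mu)=2$. By (10) and (12), applied to $F_4$, we again have $t<0$ and $\varphi^*\in\{0,\pi\}$. So $p_2$ tends to a point of $J$, and $\chi_B(p_2)=0$ by (5). Then (11) gives $F_2\le t<0$. This contradicts (10). ∎

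Fix $\eta$ as in Proposition 5. The function $\max_{i,j}|f_\eta(p_i)-f_\eta(p_j)|$ is continuous and positive on the compact space of squares, so it has a minimum $m_0>0$. By the Stone–Weierstrass theorem, some polynomial is within $m_0/3$ of $f_\eta$ on $S^2$. That polynomial has no table of side $s$. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

On $\mathbb C^n$ we use the standard Hermitian product and the symplectic form $\omega(x,y)=\operatorname{Re}\langle ix,y\rangle$.

### 3.1 Two known tools

**Theorem (Fukaya [Fu], Irie [Ir, §3]; see also [La, Theorem 1.1]).** *Let $L\subset\mathbb C^n$ be a closed, connected, embedded Lagrangian submanifold which is orientable, spin and aspherical. Then some element of $\pi_1(L)$ has Maslov index $2$ and has a centraliser of finite index.*

Irie states the conclusion as the nonvanishing of $H_n(\,\cdot\,;\mathbb R)$ for the space of free loops in some homology class of Maslov index $2$. This gives the form above. Indeed, a component of the free loop space is homotopy equivalent to the cover of $L$ associated with the corresponding centraliser, and a cover with $H_n\ne0$ is compact.

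**Clean surgery** ([Po]; [MW, §2.2.2]). Let closed Lagrangians $L_0,L_1$ meet cleanly along a component $K$ of codimension $2$ in each. Suppose that the normal bundle of $K$ in $L_0$ is framed. By Poźniak's normal form, recalled in [MW], a neighbourhood of $K$ is symplectomorphic to a neighbourhood of $K\times0$ in $T^*K\times\mathbb C^2$, with
$$
L_0=K\times\mathbb R^2,\qquad L_1=K\times i\mathbb R^2 .
$$
Let $\Gamma\subset\mathbb C\setminus0$ be the curve obtained by rounding, close to $0$, the corner between the positive real and imaginary axes. Replace $L_0\cup L_1$ near $K$ by the embedded Lagrangian
$$
K\times\{\zeta v:\zeta\in\Gamma,\ v\in S^1\subset\mathbb R^2\}.
$$
Topologically, this removes a tubular neighbourhood of $K$ from each $L_i$. It glues the two boundaries $K\times S^1$ by the identity, using the given normal framing in $L_0$ and the symplectically dual one in $L_1$.

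### 3.2 The linear midpoint relation

Assume first that $\gamma$ is smooth. We may take $q_1,\dots,q_4$ to lie on the unit circle of $\mathbb C$, in cyclic order. No three of them are collinear. The diagonals cross at a point
$$
q_0=k_1q_1+k_3q_3=k_2q_2+k_4q_4,\qquad k_j>0,\quad k_1+k_3=k_2+k_4=1 .
$$
Consider the complex vector space
$$
V=\{(z_1,\dots,z_4):\ z_j=b+q_ja,\ \ a,b\in\mathbb C^2\}.
$$
In each such quadruple, the chords $z_1z_3$ and $z_2z_4$ have the common weighted midpoint $b+q_0a$. Both $(z_1,z_3)$ and $(z_2,z_4)$ are complex linear coordinates on $V$, and
$$
k_1|z_1|^2+k_3|z_3|^2=|a|^2+|b|^2+2\operatorname{Re}\langle q_0a,b\rangle=k_2|z_2|^2+k_4|z_4|^2 .
$$
Let $\omega_j$ be the pullback of $\omega$ by $z_j$. Polarising the last identity gives
$$
\Omega:=k_1\omega_1+k_3\omega_3=k_2\omega_2+k_4\omega_4 . \tag{13}
$$
The coordinates $(\sqrt{k_1}\,z_1,\sqrt{k_3}\,z_3)$ identify $(V,\Omega)$ with standard $\mathbb C^4$.

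Let $\Pi:S^3\to S^2\subset\mathbb C\times\mathbb R$ be the Hopf map,
$$
\Pi(z',z'')=\big(2z'\overline{z''},\ |z'|^2-|z''|^2\big).
$$
Unitary maps of $\mathbb C^2$ cover rotations of $S^2$. The torus $T=\Pi^{-1}(\gamma)$ is invariant under unit complex scalars. It is Lagrangian, because its tangent plane at $z$ contains $iz$, and $\omega(iz,\cdot)$ vanishes on $T_zS^3$. By (13),
$$
L_0=\{z_1,z_3\in T\},\qquad L_1=\{z_2,z_4\in T\}
$$
are embedded Lagrangian $4$-tori in $V$.

**Lemma 6.** *If $\gamma$ contains no similar copy of $(q_1,\dots,q_4)$, then $L_0\cap L_1=D\sqcup D'$, where*
$$
D=\{a=0,\ b\in T\},\qquad D'=\{b=0,\ a\in T\}.
$$

*Proof.* Both sets lie in $L_0\cap L_1$. At any point of $L_0\cap L_1$,
$$
1=|z_j|^2=|a|^2+|b|^2+2\operatorname{Re}\langle q_ja,b\rangle\qquad(j=1,\dots,4).
$$
Since the $q_j$ are not collinear, $\langle a,b\rangle=0$.

Suppose that $a$ and $b$ are both nonzero. A unitary map takes them to $(\alpha,0)$ and $(0,\beta)$ with $\alpha,\beta>0$. Up to a rotation, the four points $\Pi(z_j)\in\gamma$ are then $(2\alpha\beta\,q_j,\ \alpha^2-\beta^2)$. These form a similar copy of $(q_1,\dots,q_4)$. So $a=0$ or $b=0$. ∎

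Assume for contradiction that $\gamma$ contains no such copy.

### 3.3 The two intersections

At a point of $D$ or $D'$ we have $z_j=\varepsilon_jz$ with $z\in T$, where $\varepsilon_j=1$ on $D$ and $\varepsilon_j=q_j$ on $D'$. Put $\Lambda=T_zT$. Write tangent vectors to $V$ as $(\varepsilon_jw_j)_{j=1}^4$. They are exactly those of the form
$$
w_j=\beta+\hat q_j\alpha,\qquad \alpha,\beta\in\mathbb C^2,
$$
where $\hat q_j=q_j$ on $D$ and $\hat q_j=\overline{q_j}$ on $D'$. Such a vector is tangent to $L_0$ exactly when $w_1,w_3\in\Lambda$. It is tangent to $L_1$ exactly when $w_2,w_4\in\Lambda$.

Choose unitary coordinates in which $\Lambda=\mathbb R^2$. If the vector is tangent to both, the real-affine map $q\mapsto\operatorname{Im}(\beta+q\alpha)$ vanishes at three non-collinear points. Then $\alpha=0$ and $\beta\in\Lambda$, so the vector is tangent to $D$ or $D'$ respectively. Hence **both intersections are clean**.

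For $x\in\Lambda$, let $N_0x$ be the tangent vector with $(w_1,w_3)=(0,x)$. Let $N_1x$ be the one with $(w_2,w_4)=(0,x)$. These maps identify $\Lambda$ with the normal spaces of the intersection in $L_0$ and in $L_1$.

The vector $N_0x$ has $w_4=\tau x$, where $\tau=(\hat q_4-\hat q_1)/(\hat q_3-\hat q_1)\notin\mathbb R$. The Hermitian product is real on $\Lambda$. So the second expression in (13) gives
$$
\Omega(N_0x,N_1y)=k_4\,\omega(\tau x,y)=\nu\,\langle x,y\rangle,\qquad \nu=-k_4\operatorname{Im}\tau\ne0. \tag{14}
$$
The number $\nu$ is constant on each of $D$ and $D'$.

### 3.4 The surgered manifold

Perform clean surgery along $D$ and $D'$. By Lemma 6, the result is a closed embedded Lagrangian $L\subset V\cong\mathbb C^4$.

**Lemma 7.** *The manifold $L$ is diffeomorphic to $T\times\Sigma$, where $\Sigma$ is the closed orientable surface of genus $3$. Every element of $\pi_1(T)\times1$ has Maslov index divisible by $4$.*

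*Proof.* The principal circle bundle $T\to\gamma$ is trivial. So we may identify $T$ with the group $\mathbb R^2/\mathbb Z^2$ in such a way that unit scalars act by translations. Write $\ominus$ for subtraction in this group. Identify $L_0$ and $L_1$ with $T\times T$ by
$$
(z_1,\ z_3\ominus z_1)\qquad\text{and}\qquad(z_2,\ z_4\ominus z_2).
$$
In both products, each of $D$ and $D'$ has the form $T\times\{\text{point}\}$. Its copy in $L_0$ is identified with its copy in $L_1$ by a translation of $T$, which is isotopic to the identity.

Let $(e_1,e_2)$ be the standard translation-invariant frame of $T$. The product normal framings are $(N_0e_1,N_0e_2)$ and $(N_1e_1,N_1e_2)$. By (14), the framing dual to the first differs from the second by the matrix function $\nu^{-1}G^{-1}$, where $G=(\langle e_i,e_j\rangle)$ is positive definite.

Positive definite matrices form a convex set, and $-\mathrm{Id}\in SO(2)$. So, for either sign of $\nu$, this matrix function is homotopic in $GL_2^+(\mathbb R)$ to the constant $\mathrm{Id}$. Both gluing maps are therefore isotopic to the identity of $T\times S^1$ in product coordinates.

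It follows that $L\cong T\times\Sigma$. Here $\Sigma$ is made from two tori by removing two discs from each and gluing corresponding boundary circles by translations. Giving the two tori opposite orientations orients $\Sigma$. Its Euler characteristic is $-4$, so its genus is $3$.

An element of $\pi_1(T)\times1$ is represented by a loop in $L_0$, away from the surgery regions, along which $z_3\ominus z_1$ is constant. The loops $z_1$ and $z_3$ are then homotopic in $T$. The Maslov index of the loop is the sum of their Maslov indices in $T\subset\mathbb C^2$, so it is twice that of $z_1$. The latter is even because $T$ is orientable. ∎

### 3.5 Conclusion

As a product of closed orientable surfaces of positive genus, $L$ is connected, orientable, spin and aspherical. By the Fukaya–Irie theorem, some
$$
(\ell,\sigma)\in\pi_1(T)\times\pi_1(\Sigma)
$$
has Maslov index $2$ and a centraliser of finite index.

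In a surface group of genus $3$, the centraliser of a nontrivial element is cyclic and has infinite index. Hence $\sigma=1$. By Lemma 7 the Maslov index is then divisible by $4$, a contradiction. This proves Theorem 2 for smooth curves.

Finally, let $\gamma$ be a $C^1$ embedding. Approximate it in the $C^1$ topology by smooth embeddings into $S^2$. Each of these contains a similar copy of $(q_1,\dots,q_4)$. Pass to a subsequence along which the parameters of the four vertices converge. The limit is either a similar copy on $\gamma$ or a single point.

In the latter case the four parameters have the same limit, since $\gamma$ is injective. By $C^1$ convergence, the directions of all chords between the vertices then converge to one tangent line. This is impossible, because three of the vertices always form a triangle of a fixed nondegenerate shape. This proves Theorem 2. ∎
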